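\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{corx}{Corollary}
\newtheorem*{claim}{Claim}

\title{The $N$-vortex problem is non-integrable and disintegrated for $N\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N\geq4$ point vortices in the plane with arbitrary non-zero vorticities. We show that the system, reduced by the Euclidean motions, has no meromorphic first integral besides the classical ones, and that the type of a general motion is minimal and disintegrated. In particular, a general motion cannot be obtained from classical functions and solutions of differential equations of lower order.
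\end{abstract}

\textbf{The integrability problem for point vortices.} Point vortices with vorticities $\Gamma_1,\dots,\Gamma_N\in\mathbb R^*$ and positions $z_1,\dots,z_N\in\C$ obey the Helmholtz--Kirchhoff equations. Treat $w_j=\bar z_j$ as independent variables, write $z_{jk}=z_j-z_k$, and multiply time by a constant. The equations become
\[
\dot z_j=\sum_{k\neq j}\frac{\Gamma_k}{w_{jk}},\qquad \dot w_j=-\sum_{k\neq j}\frac{\Gamma_k}{z_{jk}}.
\]
They are Hamiltonian for $\omega=\sum\Gamma_j\,dz_j\wedge dw_j$. Two first integrals are invariant under Euclidean motions, the energy $H$ and the function $L$:
\[
H=\sum_{j<k}\Gamma_j\Gamma_k\log(z_{jk}w_{jk}),\qquad L=\sum_{j<k}\Gamma_j\Gamma_k\,z_{jk}w_{jk}.
\]
Fixing $L=c\neq0$ and dividing by the Euclidean motions gives a symplectic variety $Y$ of dimension $2N-4$, with a vector field $v$. We call $(Y,v)$ the \emph{reduced system}.

For $N=3$ the reduced system is integrable. So is the motion of four vortices with zero total vorticity and zero impulse \cite{Eck}, a case in which $L=0$. Otherwise non-integrability is expected for $N\geq4$, on the basis of numerical experiments \cite{AP,EA}; see the survey \cite{MV}. The proofs known to us are perturbative in the vorticities. Ziglin \cite{Zig} treated three vortices together with a passive one. Koiller and Carvalho \cite{KC}, and Castilla, Moauro, Negrini and Oliva \cite{CMNO}, treated four vortices of which two, respectively one, are sufficiently weak. These results leave open, for example, the case of four equal vortices. For the planar Newtonian $N$-body problem, in contrast, non-integrability by rational integrals is known for all positive masses \cite{MPC}.

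We settle the complex-analytic form of the problem for all $N$ and all vorticities.

\begin{thmx}[Analytic version]\label{A}
Let $N\geq4$ and $\Gamma_1,\dots,\Gamma_N\in\mathbb R^*$. Let $\Phi$ be a first integral of the reduced system which is meromorphic on $Y$, or on the covering of $Y$ where $H$ is single-valued. Then $d\Phi\wedge dH=0$.
\end{thmx}

Complete integrability would require $N-3$ integrals independent of $H$, and the theorem excludes even one. It concerns the complex phase space. Unlike \cite{Zig,KC,CMNO}, it does not produce chaotic real orbits. \\

\textbf{Irreducibility of a general motion.} A non-integrable system might still be solvable through equations of lower order, or through linear equations. Our second result rules this out. Let $k_0$ be the algebraic closure of $\mathbb Q(\Gamma_1,\dots,\Gamma_N,c)$. A solution $y(t)$ of the reduced system is \emph{general} if $y(0)$ is generic in $Y$ over $k_0$. Almost every real initial condition gives a general solution.

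\begin{thmx}[Model-theoretic version]\label{B}
Under the hypotheses of Theorem~\ref{A}, let $y$ be a general solution and let $d$ be the transcendence degree of $\C(y)$ over $\C$. Then $d\in\{2N-5,2N-4\}$, and the type of $y$ over $\C$ in the theory $\mathbf{DCF}_0$ is minimal and disintegrated.
\end{thmx}

Minimality means that $y$ has transcendence degree $0$ or $d$ over every differential field containing $\C$. Disintegration means that realizations of this type which are pairwise algebraically independent over such a field are algebraically independent over it. The value $2N-5$ occurs for instance when the products $\Gamma_j\Gamma_k$ are commensurable, since a power of $e^H$ is then a rational function.

\begin{corx}
Let $\C=K_0\subset\dots\subset K_s$ be differential fields of meromorphic functions such that each step is strongly normal or has transcendence degree less than $d$. Along a general solution, none of the squared distances $z_{jk}w_{jk}$ belongs to $K_s$.
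\end{corx}

Thus the reduced system is irreducible in the sense of Nishioka and Umemura \cite{Ume}. \\

\textbf{Invariant webs and binary collisions.} We follow the method introduced by Jaoui \cite{J1} for generic planar vector fields, and extended to higher dimension in \cite{J2}. An algebraic factor of a vector field gives an invariant web, so one classifies the invariant webs. For this, one observes that the curves along which an invariant structure degenerates are themselves invariant, and one examines them at a zero of the vector field.

\begin{thmx}\label{C}
Under the hypotheses of Theorem~\ref{A}, let $\lambda\in\C$. The only irreducible algebraic webs on $Y$ invariant under $e^{\lambda H}v$ are $0$, $\C v$, $\ker dH$ and $TY$.
\end{thmx}

The criteria of \cite{J1,J2} require a zero of $v$ through which no invariant curve passes, and we do not know such a zero here. We work instead near the divisor $w_1=w_2$, on which the positions $z_1,z_2$ are still distinct. The orbits in this divisor are punctured lines. Their holonomy is close to the identity, and is given to first order by hypergeometric Hamiltonians on the phase space of $N-1$ vortices. Theorem~\ref{C} for $N-1$ vortices implies that these Hamiltonians generate a Lie algebra with arbitrary jets. This in turn gives Theorems~\ref{A} and~\ref{C} for $N$ vortices. Jaoui's argument at a zero is used to start the induction.

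Several other ideas are borrowed. Merging two close vortices is the device of Khanin's construction of invariant tori \cite{Kha}. Letting invariant structures degenerate with a parameter goes back to Poincar\'e; see \cite{CD} for a modern form. Commutators of maps close to the identity are used as in \cite{Ghy,LR}, and characteristic covectors as in \cite{GQS}. \\

Section 1 recalls the reduction and treats three vortices. Section 2 computes the holonomy along a collision. Section 3 proves Theorem~\ref{C}. Section 4 proves Theorems~\ref{A} and~\ref{B} and the corollary.

\tableofcontents

\section{Preliminaries on the reduced system and its webs}

\subsection{Reduction}
The Hamiltonian field $X_F$ of a function $F$ is given by $\Gamma_j\dot z_j=\partial F/\partial w_j$ and $\Gamma_j\dot w_j=-\partial F/\partial z_j$. We put $\{F,G\}=X_FG$, so that $[X_F,X_G]=X_{\{F,G\}}$.

The complex Euclidean group acts by $(z_j,w_j)\mapsto(\mu z_j+\alpha,\mu^{-1}w_j+\beta)$. Its moment map has components $P=\sum\Gamma_jz_j$, $Q=\sum\Gamma_jw_j$ and $I=\sum\Gamma_jz_jw_j$, and $L=(\sum\Gamma_j)I-PQ$. Whether or not $\sum\Gamma_j$ vanishes, the set $\{L=c\}\subset\C^{2N}$ is the preimage of a two-dimensional orbit under the moment map, and the group acts freely on it. The quotient $\overline Y$ is therefore symplectic of dimension $2N-4$. The Hamiltonian field of an invariant function projects to its Hamiltonian field on $\overline Y$.

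Taking the \emph{shapes} of $z$ and $w$, that is, their classes modulo affine maps, identifies $\overline Y$ with the complement of $\{L=0\}$ in $\mathbb P^{N-2}\times\mathbb P^{N-2}$. The variety $Y\subset\overline Y$ is the complement of the collision divisors $z_{jk}=0$ and $w_{jk}=0$. The function $H$ is multivalued, but $dH$ and $v=X_H$ are rational. Rescaling $z$ identifies the systems obtained for different values of $c$, up to the unit of time.

\subsection{Invariant webs}

\begin{defn}
A \emph{web of rank $r$} on a smooth irreducible variety $S$ is a finite-valued algebraic field of $r$-dimensional tangent subspaces on a dense open set. Equivalently, it is a subvariety of the Grassmann bundle whose components are dominant and generically finite over $S$. It is \emph{invariant} under a vector field if the local flow preserves it.
\end{defn}

Integrability of the subspaces is not required. The irreducible components of an invariant web are invariant.

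Let $S$ be symplectic and let $E$ be a multivalued function such that $d\log E$ is rational. The branches of $X_E$ differ by constant factors, so invariance under $X_E$ makes sense. We say that \emph{$X_E$ has only standard webs} if its irreducible invariant webs are $0$, $\C X_E$, $\ker dE$ and $TS$.

We use the following remark, as in \cite{J1}. Let $X$ be a holomorphic vector field and $R$ a meromorphic tensor whose Lie derivative along $X$ is holomorphic. Then \emph{$X$ is tangent to the polar divisor of $R$}, since otherwise the derivative would have a pole of higher order.

\subsection{Hamiltonian fields on surfaces}
In this subsection $S$ is a symplectic surface and $E$ is as above.

\begin{lem}\label{period}
Suppose that, in local coordinates $(s,p)$ centred at some point of $S$, the function $E$ is $(sp)^{-\nu}$ times a holomorphic unit, with $\nu>0$. Then $X_E$ has only standard webs.
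\end{lem}

\begin{proof}
Suppose that an irreducible invariant web of rank one is not $\C X_E$. Write its branches as $\ker\theta_i$ with $\theta_i(X_E)=1$, and let $\theta$ be the mean of the $\theta_i$. Then $E\theta$ is rational, $\theta$ is invariant, and $\theta(X_E)=1$. Cartan's formula gives $\iota_{X_E}d\theta=0$, so $\theta$ is closed. Its polar curves are invariant, hence lie in levels of $E$.

Write $E=\eta^{-\nu}$, where $\eta$ is $sp$ times a unit. The integral of $\theta$ over the vanishing cycle of a general small level of $\eta$ is locally constant in $\eta$. But this integral is the period of $X_E=-\nu\eta^{-\nu-1}X_\eta$, which is a non-zero constant times $\eta^{1+\nu}(1+O(\eta))$. This is a contradiction.
\end{proof}

\begin{lem}\label{morse}
Let $R$ be a rational vector field with $[X_E,R]=kX_E$ and $k\neq0$. Then every non-degenerate critical point of $E$ lies on a polar curve of $R$.
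\end{lem}

\begin{proof}
Otherwise $R$ is holomorphic at such a point. The linear part $M$ of $X_E$ there is invertible, so the relation forces $R$ to vanish at the point. Taking linear parts shows that $M$ is a multiple of a commutator $[M,M']$. Hence $\operatorname{tr}M^2=0$. This is impossible, because $M$ has eigenvalues $\pm\rho$ with $\rho\neq0$.
\end{proof}

\begin{lem}\label{three}
For three vortices with non-zero vorticities, $H$ has a non-degenerate critical point in $Y$.
\end{lem}

\begin{proof}
Put $\sigma=\sum_{j<k}\Gamma_j\Gamma_k$, and suppose first that $\sigma\neq0$. Near an equilateral configuration, the functions $M_{jk}=z_{jk}w_{jk}$ identify $Y$ with the plane $\sum\Gamma_j\Gamma_kM_{jk}=c$. The point $M_{jk}=c/\sigma$ is critical. The Hessian there is proportional to the form $\sum\Gamma_j\Gamma_k\,dM_{jk}^2$ restricted to the orthogonal of $(1,1,1)$. It is non-degenerate because $\sigma\neq0$.

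If $\sigma=0$, then $H=F(x)+F(y)$, where $x,y\in\mathbb P^1$ are the two shapes. The form $dF$ has three simple poles, so it has one zero $x_*$, which is simple. It is the shape $z_{12}:z_{23}:z_{31}=\Gamma_1\Gamma_2:\Gamma_2\Gamma_3:\Gamma_3\Gamma_1$. At $(x_*,x_*)$, the form $L$ takes the value $\sum(\Gamma_j\Gamma_k)^3=3(\Gamma_1\Gamma_2\Gamma_3)^2\neq0$, so this point lies in $Y$.
\end{proof}

\section{Holonomy along a binary collision}

\subsection{The limit algebra}
We shall construct a collision divisor $\Delta\subset\overline Y$ with the following features. The foliation by the orbits of $v$ extends regularly across the general point of $\Delta$, and is tangent to $\Delta$. Its leaves in $\Delta$ are the general fibres of a rational map $\Delta\dashrightarrow S$, where $S$ is symplectic of dimension $2N-6$. Finally, $\Delta$ has a multivalued local equation $\eps$ such that $d\log\eps$ is a constant multiple of $dH$.

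Fix a very general point $\xi_0\in S$ and a transversal at a point of the corresponding leaf. It has local coordinates $(\xi,\eps)$, where $\xi$ restricts on $\eps=0$ to the projection to $S$.

\begin{defn}
A germ of function $F$ at $\xi_0$ is \emph{leading of order $k\geq1$} if the holonomy of some loop in the leaf has the form
\[
(\xi,\eps)\longmapsto\big(\xi+\eps^kX_F(\xi)+O(\eps^{k+1}),\ \eps\big).
\]
\end{defn}

Taking commutators of loops shows that the bracket of leading functions of orders $k$ and $k'$ is leading of order $k+k'$.

\begin{prop}\label{limit}
Let $N\geq4$. If $N\geq5$, assume Theorem~\ref{C} for $N-1$ vortices. Then there are $\Delta,S,\eps$ as above and a complex Lie algebra $\g$, generated by leading functions, with the following properties. Here $E,K\in\g$ are constant multiples of two leading functions.
\begin{itemize}
\item[(i)] The form $d\log E$ is rational. For each $k$, the space of $k$-jets of elements of $\g$ depends rationally on the point of $S$.
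\item[(ii)] The functions $X_E^nK$, $n\geq0$, are linearly independent modulo constants.
\item[(iii)] $X_E$ has only standard webs.
\item[(iv)] There is no rational vector field $R$ on $S$ such that $[X_F,R]=kX_F$ for every $k$ and every $F\in\g$ which is leading of order $k$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section. We call the vorticities \emph{exceptional} if $N=4$ and they are proportional to a permutation of $(1,1,-1,-1)$. That case is treated in Section~\ref{exc}.

\subsection{Merging two vortices}
Suppose that $\Gamma_0:=\Gamma_1+\Gamma_2\neq0$, and write
\[
z_1=z_0+\Gamma_2\tau,\quad z_2=z_0-\Gamma_1\tau,\quad w_1=w_0+\Gamma_2p,\quad w_2=w_0-\Gamma_1p.
\]
A prime denotes the objects attached to the \emph{merged system}, made of the $N-1$ vortices numbered $0,3,\dots,N$. We have $\omega=\omega'+\Gamma_0\Gamma_1\Gamma_2\,d\tau\wedge dp$. For $l\geq3$ put $x_l=z_l-z_0$ and $y_l=w_l-w_0$, and set
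\[
E=e^{-H'/\Gamma_1\Gamma_2},\qquad
\varphi(u)=(1-\Gamma_2u)^{-1/\Gamma_2}(1+\Gamma_1u)^{-1/\Gamma_1}=1+\tfrac{\Gamma_0}{2}u^2+O(u^3).
\]
Substitution in $H$ gives
\[
\eps:=\Gamma_0^{-2}e^{H/\Gamma_1\Gamma_2}=\tau p\,E^{-1}\prod_{l\geq3}\varphi(\tau/x_l)^{-\Gamma_l}\,\varphi(p/y_l)^{-\Gamma_l}.
\]
Away from the \emph{punctures} $\tau=0$, $\tau=x_l/\Gamma_2$ and $\tau=-x_l/\Gamma_1$, we can solve for $p$:
\[
p=\eps\,\frac E\tau\prod_{l\geq3}\varphi(\tau/x_l)^{\Gamma_l}+O(\eps^2).
\]

On a level of $\eps$, take $\tau$ as the time. The variables of the merged system then follow the time-dependent Hamiltonian $-\Gamma_0\Gamma_1\Gamma_2\,p$. Hence the foliation extends across $\Delta=\{p=0\}$, where its leaves are the punctured $\tau$-lines. Since $L=L'$ on $\Delta$, the space of these leaves in the quotient is $S=Y'$.

Let $\gamma$ be a loop in the punctured line along which the product above returns to its initial branch, and put
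\[
\Psi_\gamma(z)=\oint_\gamma\ \prod_{l\geq3}\varphi(\tau/x_l)^{\Gamma_l}\,\frac{d\tau}{\tau}.
\]
This function depends only on the shape of $(z_0,z_3,\dots,z_N)$. The holonomy of $\gamma$ preserves $\eps$ and equals
\[
\mathrm{id}-\eps\,\Gamma_0\Gamma_1\Gamma_2\,X_{E\Psi_\gamma}+O(\eps^2).
\]
It preserves $L$ and commutes with the Euclidean group, so the same formula holds in the quotient. Thus $E\Psi_\gamma$ is, up to a constant factor, leading of order one. Let $\mathcal V$ be the complex span of the $\Psi_\gamma$, and let $\g$ be the Lie algebra generated by $E\mathcal V$. A loop around $\tau=0$ gives a non-zero constant $\Psi_\gamma$, so $E\in\g$.

\begin{proof}[Proof of (i)]
The space $\mathcal V$ is finite-dimensional, since $\Psi_\gamma$ depends only on a twisted homology class. It is stable under analytic continuation, which deforms the loops and multiplies the integrand by constants. Its elements have moderate growth, by the regularity of the Gauss--Manin connection \cite{Del}. Hence the space of $r$-jets of $\mathcal V$ depends rationally on the point, for every $r$.

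The $k$-jet at $\xi$ of a bracket of $n$ generators $E\Psi_1,\dots,E\Psi_n$ is $E(\xi)^n$ times a multilinear expression in the jets of the $\Psi_i$. The coefficients of this expression are rational in $\xi$, because $d\log E$ is rational. The scalar $E(\xi)^n$ does not affect the span, and (i) follows.
\end{proof}

\subsection{Choice of the pair and of the loop}
For some pairs of vortices, all the $\Psi_\gamma$ are constant. We must therefore choose the pair with care.

\begin{lem}\label{choice}
Suppose that the vorticities are not exceptional. One can number the vortices so that $\Gamma_0\neq0$, and find $\Psi=\Psi_\gamma$ and distinct $j,k\in\{0,3,\dots,N\}$, such that:
\begin{itemize}
\item $\Gamma_j+\Gamma_k\neq0$ and $\nu:=\Gamma_j\Gamma_k/\Gamma_1\Gamma_2>0$;
\item on a general line with direction $\partial=\Gamma_k\partial_{z_j}-\Gamma_j\partial_{z_k}$, the function $\Psi$ is non-constant and stays bounded as $z_{jk}\to0$ along a ray.
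\end{itemize}
\end{lem}

\begin{proof}
We may multiply all vorticities by a non-zero real constant. We may also construct $\gamma$ at any convenient configuration and then continue it to $\xi_0$.

In the first three cases below we take $(j,k)=(0,3)$. Put $\tau=x_3u$ and $\rho_l=x_3/x_l$, and let $\gamma$ be a fixed loop in the $u$-plane. Then
\[
\Psi=\oint_\gamma\varphi(u)^{\Gamma_3}\prod_{l\geq4}\varphi(\rho_lu)^{\Gamma_l}\,\frac{du}{u}
\]
is holomorphic near $\rho=0$. On a general line, $\rho\to0$ as $z_{03}\to0$. So it suffices to show that $\Psi$ is not a constant function of $\rho$. Setting $\rho_l=0$ for $l\geq5$ gives $\sum_r c_rm_r\rho_4^r$, where
\[
\varphi(u)^{\Gamma_4}=\sum_rc_ru^r,\qquad m_r=\oint_\gamma\varphi(u)^{\Gamma_3}u^{r-1}\,du .
\]
Note that $c_2=\Gamma_0\Gamma_4/2\neq0$. We need $c_rm_r\neq0$ for some $r\geq1$.

\emph{Case 1: three vorticities have the same sign, and two of these are equal.} Number them $1,2,3$ with $\Gamma_1=\Gamma_3$. Then $\varphi^{\Gamma_3}$ has a simple pole at $u=-1/\Gamma_1$. A small circle around this pole gives $m_2\neq0$.

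\emph{Case 2: three distinct vorticities have the same sign.} Number them so that $0<\Gamma_3<\Gamma_1,\Gamma_2$. Then $a=\Gamma_3/\Gamma_2$ and $b=\Gamma_3/\Gamma_1$ lie in $(0,1)$. For a Pochhammer loop around $-1/\Gamma_1$ and $1/\Gamma_2$, the number $m_2$ is a non-zero multiple of the integral of $u\,\varphi^{\Gamma_3}du$ between these points. The substitution $u=(\Gamma_0t-\Gamma_2)/\Gamma_1\Gamma_2$ turns it into a non-zero multiple of
\[
\int_0^1(\Gamma_0t-\Gamma_2)\,t^{-b}(1-t)^{-a}\,dt=B(1-a,1-b)\,\frac{\Gamma_1-\Gamma_2}{2-a-b}\neq0 .
\]

\emph{Case 3: the vorticities are $(1/n,-1,1,-1/m)$ with $n\geq2$ and $m\geq1$ integers.} Keep this numbering. Then $\Gamma_0+\Gamma_3=1/n$ and $\nu=n-1$. The function $\varphi^{\Gamma_3}$ has a pole of order $n$ at $u_0=-n$. A small circle around it gives $m_r=q(r)u_0^r$, where $q$ is a non-zero polynomial. The function $\varphi^{\Gamma_4}=(1+u)^{-1/m}(1+u/n)^{n/m}$ is not a polynomial. Hence $c_rm_r\neq0$ for infinitely many $r$.

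\emph{Case 4: none of the above.} Then $N=4$, with two vorticities of each sign. We claim that they can be numbered so that $\Gamma_1,\Gamma_2>0$ and, for each $l\in\{3,4\}$, at least one of the exponents $-\Gamma_l/\Gamma_1$, $-\Gamma_l/\Gamma_2$ is not an integer.

Suppose not, and normalize the vorticity of largest modulus to be $1$. Failure for the positive pair shows that some vorticity is $-1$ and that the positive pair is $(1,1/n)$ with $n$ an integer. Failure for the negative pair then shows that this pair is $(-1,-1/m)$ with $m$ an integer. Up to a global sign, this is Case 3 or the exceptional case. This proves the claim.

Take $(j,k)=(3,4)$. Choose punctures $\tau_3$ and $\tau_4$, attached to $x_3$ and $x_4$, whose exponents $\alpha,\beta>0$ are not integers. Let $\gamma$ be a Pochhammer loop around them. As $\tau_3/\tau_4\to1$, the function $\Psi$ is asymptotic to a non-zero multiple of $(1-\tau_3/\tau_4)^{1+\alpha+\beta}$. So $\Psi$ is a non-constant function of the shape, which is one-dimensional and varies along general lines of direction $\partial$.

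As $z_{34}\to0$ along a ray, the continued loop can be kept in a compact subset of $\C^*$, with bounded length. All four exponents are positive, so the integrand stays bounded, and so does $\Psi$.
\end{proof}

\subsection{Proof of Proposition \ref{limit} in the non-exceptional case}
Choose $\Psi,j,k$ as in Lemma~\ref{choice}, and put $K=E\Psi$.

\begin{proof}[Proof of (ii)]
The function $X_E^nK$ is a non-zero constant times $E^{n+1}v'^{\,n}\Psi$. We compute its order along the divisor $w_{jk}=0$. Let $F(z)=\sum\Gamma_a\Gamma_b\log z_{ab}$, summed over the pairs of the merged system, and let $U=e^{F/\Gamma_j\Gamma_k}$. The polar part of $v'$ along the divisor is $w_{jk}^{-1}\partial$, and $v'(w_{jk})=-\partial U/U$. Induction on $n$ therefore gives
\[
v'^{\,n}\Psi=w_{jk}^{-n}\,U^{-n}\,(U\partial)^n\Psi+O\big(w_{jk}^{-n+1}\big).
\]
On a general line of direction $\partial$, write $U\partial=d/dt$. Near $z_{jk}=0$ the function $U$ is $z_{jk}$ times a unit. So $t$ is a non-zero multiple of $\log z_{jk}$ plus a holomorphic function. If $(U\partial)^n\Psi$ vanished identically, $\Psi$ would be a polynomial in $t$. It would then be constant or unbounded, contrary to Lemma~\ref{choice}.

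Since $\Gamma_j+\Gamma_k\neq0$, the divisor $w_{jk}=0$ meets the level $L'=c$ above a general $z$. Hence $X_E^nK$ has order exactly $-(n+1)\nu-n$ along it. These orders are negative and distinct, which proves (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
For $N\geq5$ this is the induction hypothesis, with $\lambda=-1/\Gamma_1\Gamma_2$. For $N=4$, the point $z_{jk}=w_{jk}=0$ belongs to $\overline{Y'}$, because $\Gamma_j+\Gamma_k\neq0$ makes $L'$ non-zero there. Lemma~\ref{period} applies at this point.
\end{proof}

\begin{proof}[Proof of (iv)]
Such a field $R$ would satisfy $[X_E,R]=X_E$ and $[X_K,R]=X_K$.

Let $N\geq5$, so that $\dim S\geq4$. If $R$ is not collinear with $X_E$, the two fields span an invariant web of rank two, contrary to (iii). If $R=fX_E$, then $X_Ef=1$ and $Ef$ is rational. Then $\ker df$ is an invariant algebraic hyperplane field transverse to $X_E$, again contrary to (iii).

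Let $N=4$. By Lemmas~\ref{morse} and~\ref{three}, $R$ has a polar curve $C$ in $Y'$. The field $X_E$ is tangent to $C$, so $E$ is locally constant on $C$. Let $x$ be the shape of $z$. The function $E$ is not constant on any fibre of $x$, since $dH'$ has poles at the collisions in such a fibre. So $x$ is non-constant on $C$, and $K$ continues analytically to the general point of $C$. The field $X_K$ is tangent to $C$ as well. Therefore $\Psi(x)=K/E$ is constant on $C$, which is impossible.
\end{proof}

\subsection{The exceptional vorticities}\label{exc}
Let the vorticities be $(1,-1,1,-1)$. Then $L=-PQ$, so we may take $c=-1$ and use the rotations to impose $P=Q=1$. Put $a=z_{12}-z_{34}$ and $\zeta=z_1+z_2-z_3-z_4$, and let $b,\chi$ be the same expressions in $w$. With $f(u)=1/(1-u^2)$ we find
\[
4\omega=d\zeta\wedge db+da\wedge d\chi,\qquad e^H=16\,\big(f(a)-f(\zeta)\big)\big(f(b)-f(\chi)\big).
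\]
Take $\Delta=\{b=1\}$ and $\eps=16e^{-H}$, and let $S$ be the $(a,\chi)$-plane. Put $D=f(a)-f(\zeta)$ and $g=f-\frac14$. Then $1-b^2=\eps D/(1+\eps Df(\chi))$, so
\[
b=1-\tfrac12\eps D+\tfrac12\eps^2D^2g(\chi)+\eps^3b_3+O(\eps^4),
\]
where $b_3$ is a rational function, even in $\zeta$.

With $\zeta$ as the time, the motion on $S$ has a constant multiple of $b$ as its Hamiltonian. Up to a function of $\zeta$ alone, the term of order one is the autonomous Hamiltonian $-\frac12\eps f(a)$. Conjugate by its flow, starting from the base point $\zeta_0$. This does not change the holonomy, and it replaces $b$ by
\[
\tfrac12\eps^2D^2g(\chi)+\eps^3\big(b_3+\kappa\,(\zeta-\zeta_0)\,D^2f'(a)f'(\chi)\big)+O(\eps^4),
\]
with a constant $\kappa\neq0$. Up to order three, the holonomy is obtained by integrating this expression along the loop.

The residue of $D^2d\zeta$ at $\zeta=1$ is $g(a)$. On a large circle, even functions have zero integral, and $D^2=f(a)^2+2f(a)\zeta^{-2}+O(\zeta^{-4})$. Hence, up to non-zero constants,
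\[
E=g(a)g(\chi)\qquad\text{and}\qquad K=f(a)f'(a)f'(\chi)
\]
are leading of orders two and three. Let $\g$ be the Lie algebra they generate. It consists of rational functions, so (i) holds.

Put $s=a-1$ and $p=\chi-1$. Near $s=p=0$, and up to units, $E=(sp)^{-1}$ and $K=s^{-3}p^{-2}$. Lemma~\ref{period} gives (iii). The bracket of $(sp)^{-1}$ with $s^{-i}p^{-j}$ is a non-zero multiple of $(i-j)s^{-i-2}p^{-j-2}$. So $X_E^nK$ is $s^{-3-2n}p^{-2-2n}$ times a unit, which gives (ii).

Finally, the origin $a=\chi=0$ is a non-degenerate critical point of $E$. A field $R$ as in (iv) would have a polar curve through it, by Lemma~\ref{morse}. Both $E$ and $K$ would be constant on this curve. But near the origin $K$ vanishes only on the two axes, and $E$ is not constant on either of them. This proves (iv) and completes the proof of Proposition~\ref{limit}. \qed

\section{Invariant webs of the $N$-vortex problem}

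We argue by induction on $N\geq4$, so that Proposition~\ref{limit} is available.

\subsection{Jets of the limit algebra}
Choose Darboux coordinates at $\xi_0$, and write $T^*=T^*_{\xi_0}S$. Let $\gr_k\subset\operatorname{Sym}^kT^*$ be the space of initial terms of degree $k$ of the elements of $\g+\C$. Then $\{\gr_k,\gr_l\}\subset\gr_{k+l-2}$.

\begin{prop}\label{full}
For every $k$ we have $\gr_k=\operatorname{Sym}^kT^*$. In other words, every jet of Hamiltonian vector field at $\xi_0$ is the jet of $X_F$ for some $F\in\g$.
\end{prop}

\begin{proof}
By (ii), $X_E\{E,K\}\neq0$, so $d\{E,K\}$ is not proportional to $dE$. Thus $X_K$ preserves neither $\ker dE$ nor its symplectic orthogonal $\C X_E$. By (iii), the only webs invariant under both $X_E$ and $X_K$ are $0$ and $TS$.

By (i), the jets of $\g$ form algebraic vector bundles over dense open subsets of $S$. These bundles are stable under the Lie derivative along $X_F$ for $F\in\g$. Any web constructed canonically from them is therefore algebraic and invariant under $X_E$ and $X_K$. The span of the fields $X_F$ is such a web, so $\gr_1=T^*$.

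It follows that $\bigoplus\gr_k$ is stable under all partial derivatives. It is infinite-dimensional by (ii). Its annihilator, in the ring of constant coefficient differential operators, is then a homogeneous ideal of infinite codimension. By the Nullstellensatz this ideal has a non-zero root $\ell_0\in T^*$. This means that $\ell_0^k\in\gr_k$ for all $k$.

Let $\mathcal C$ be the set of non-zero $\ell\in T^*$ with $\ell^2\in\gr_2$. It contains $\ell_0$. The same construction at each general point of $S$ defines a non-zero invariant subbundle, the span of $\mathcal C$. Hence $\mathcal C$ spans $T^*$.

Join $\ell,\ell'\in\mathcal C$ by an edge if $\{\ell,\ell'\}\neq0$. The spans of the connected components of this graph are mutually orthogonal, and their sum is $T^*$. So they are symplectic subspaces, finite in number. Those of a given dimension define a web invariant under $X_E$ and $X_K$. Hence the graph is connected.

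If $\ell$ and $\ell'$ are adjacent, then $\ell\ell'$ is a multiple of $\{\ell^2,\ell'^2\}$ and lies in $\gr_2$. Suppose now that $\ell\ell'\in\gr_2$ and that $\ell'$ is adjacent to $\ell''$. The identity
\[
\{\ell\ell',\ell''^2\}=2\{\ell',\ell''\}\,\ell\ell''+2\{\ell,\ell''\}\,\ell'\ell''
\]
shows that $\ell\ell''\in\gr_2$. By connectedness all products of two elements of $\mathcal C$ lie in $\gr_2$, so $\gr_2$ is the whole symplectic Lie algebra. Each $\gr_k$ is a non-zero submodule of the irreducible module $\operatorname{Sym}^kT^*$, hence equal to it.
\end{proof}

In particular, at a general point of $S$, the fields $X_F$ with $F\in\g$ which vanish at that point have arbitrary linear parts in the symplectic Lie algebra.

\subsection{Proof of Theorem \ref{C}}
Let $\mathcal W$ be an irreducible web on $Y$ invariant under $e^{\lambda H}v$. Suppose first that $\mathcal W$ contains $v$. It is then invariant under the holonomy of the foliation by orbits. Put $V=\ker dH/\C v$. On the transversal, $V$ is the tangent bundle to the fibres of $\eps$.

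\begin{claim}
The web $(\mathcal W\cap\ker dH)/\C v$ is $0$ or $V$.
\end{claim}

\begin{proof}
Its branches form a zero-cycle in the Grassmannian of $V$, and the Chow coordinates of this cycle are rational on $\overline Y$. The Chow variety is projective, so the cycle extends holomorphically to the general point of $\{\eps=0\}$. The limit is a meromorphic family of non-empty zero-cycles in the Grassmannians of $TS$.

Let $F$ be leading of order $k$. The term in $\eps^k$ of the invariance under the corresponding holonomy map says that the limit is invariant under $X_F$. By linearity this holds for all $F\in\g$. At a general point, the limit cycle is then fixed by the symplectic group, by Proposition~\ref{full}. So it consists of trivial subspaces.
\end{proof}

\begin{claim}
The web $\mathcal W$ is not a field of planes transverse to $\ker dH$.
\end{claim}

\begin{proof}
Such a plane is spanned by $v$ and a vector $\widetilde R$ with $d\log\eps(\widetilde R)=1$, unique modulo $v$. Averaging over the branches gives a rational section $\widetilde R$ of $TY/\C v$ which is invariant under holonomy. On the transversal, write
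\[
\eps^{-1}\widetilde R=\partial_\eps+\eps^{-r}\big(R+O(\eps)\big),
\]
where the last term is tangent to the fibres of $\eps$ and $r\geq1$ is minimal. Let $F\in\g$ be leading of order $k$. Pulling back by the corresponding holonomy map adds to this vector field
\[
-k\eps^{k-1}X_F+\eps^{k-r}[X_F,R]+O(\eps^{k-r+1}),
\]
and this must vanish.

If $r>1$, then $R\neq0$ commutes with every $X_F$. At a general point, the value of $R$ is then killed by the whole symplectic Lie algebra, which is absurd. So $r=1$ and $[X_F,R]=kX_F$. In this case $\widetilde R$ is regular at the general point of $\Delta$ and tangent to $\Delta$. Its restriction to $\Delta$ is invariant along the fibres of $\Delta\dashrightarrow S$ and induces $R$. So $R$ is rational on $S$, contrary to (iv).
\end{proof}

By the two claims, an irreducible invariant web containing $v$ is $\C v$, $\ker dH$ or $TY$.

Suppose now that $\mathcal W$ does not contain $v$. Then $\mathcal W+\C v$ is one of these three webs. In the first case $\mathcal W=0$. In the other two, $\mathcal W$ is a hyperplane in $\ker dH$ or in $TY$, and does not contain $v$. The field $e^{\lambda H}v$ preserves $\omega$, so the symplectic orthogonal $\mathcal W^\perp$ is invariant. Then $\mathcal W^\perp+\C v$ is an invariant field of planes transverse to $\ker dH$, which the second claim excludes. This proves Theorem~\ref{C} for $N$ vortices and completes the induction. \qed

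\section{Non-integrability and disintegration}

\subsection{Invariant analytic sets}
A meromorphic first integral on $Y$ may have an essential singularity along $\Delta$, so we cannot pass to the limit as above. We work instead on a fixed level of $\eps$. The quantity $\mathcal Q$ in the next proof is modelled on Federer's formula for the reach of a submanifold \cite{Fed}.

\begin{lem}\label{reach}
Let $B_1\Subset B_2$ be balls centred at $0$ in $\C^{2m}$. Let
\[
f_i=\mathrm{id}+r^{k_i}Z_i+O(r^{k_i+1}),\qquad r\to0^+,
\]
be finitely many families of holomorphic maps defined near $\overline{B_2}$, where $k_i\geq1$ and the $Z_i$ are Hamiltonian. Assume that at every point of $B_2$ the $1$-jets of the $Z_i$ span $\C^{2m}\oplus\mathfrak{sp}_{2m}(\C)$ over $\mathbb R$. Then, for $r$ small enough, no proper closed analytic subset of $B_2$ invariant under the $f_i^{\pm1}$ meets $B_1$.
\end{lem}

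\begin{proof}
Let $x\in\overline{B_1}$ and let $e$ be a unit vector. The compact symplectic group is transitive on unit vectors, so there is $\Lambda\in\mathrm{Sp}_{2m}(\C)$ with $|\Lambda e|=1/4$ and $\|\Lambda^{-1}\|=4$. Apply the Chow--Rashevskii theorem on $B_2\times\mathrm{Sp}_{2m}(\C)$. It gives a composition of real-time flows of the $Z_i$ which stays in $B_2$, sends $x$ to $0$, and has derivative $\Lambda$ at $x$. The time-$s$ flow of $Z_i$ is the locally uniform limit of the iterates $f_i^{\lfloor s/r^{k_i}\rfloor}$ as $r\to0$.

By compactness we obtain constants $\delta,C>0$, independent of $r$, with the following property. For $r$ small and every pair $(x,e)$, some word $G$ in the $f_i^{\pm1}$ embeds the ball $B(x,\delta)$ in $\frac12B_1$, has second derivative of norm at most $C$ there, and satisfies
\[
\|DG(x)^{-1}\|\leq C,\qquad \|DG(x)^{-1}\|\,|DG(x)e|^2\leq\tfrac12 .
\]

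Suppose that a proper invariant analytic set $A$ meets $\overline{B_1}$. Its singular locus is invariant too. Replacing $A$ by an iterated singular locus, we may assume that $A$ meets $\overline{B_1}$ and is smooth at every point of $A\cap\overline{B_1}$. Define
\[
\mathcal Q=\sup\frac{|\ell(y-x)|}{|y-x|^2},
\]
where $x\neq y$ run over $A\cap\overline{B_1}$ and $\ell$ runs over the unit covectors vanishing on $T_xA$. This is finite, by smoothness and compactness.

Let $(x,y,\ell)$ have quotient $q>1/\delta$. Then $|y-x|\leq1/q<\delta$. Choose $G$ for $x$ and $e=(y-x)/|y-x|$. Consider the new triple formed by $G(x)$, $G(y)$ and the normalization of $\ell\circ DG(x)^{-1}$. By Taylor's formula, its quotient is at least
\[
\frac{2(q-C^2)}{(1+C^2/q)^2}.
\]
This exceeds $3q/2$ as soon as $q>q_0$, where $q_0>1/\delta$ depends only on $\delta$ and $C$. Hence $\mathcal Q\leq q_0$.

On the other hand, applying one such word shows that $A$ contains a point $x\in\frac12B_1$. Take a unit covector $\ell$ vanishing on $T_xA$. For some $i$, the number $|\ell(Z_i(x))|$ is at least a positive constant independent of $r$, $x$ and $\ell$. The point $y=f_i(x)$ then shows that $\mathcal Q$ is at least a constant times $r^{-k_i}$. This is a contradiction for $r$ small.
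\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $J$ be the space of $1$-jets of Hamiltonian fields at $\xi_0$. By Proposition~\ref{full}, there are leading functions $F_1,\dots,F_h$ whose fields give a complex basis of $J$.

Every polynomial is the Poisson bracket of a linear form and a polynomial. By induction, every term of the lower central series of $\g$ therefore has arbitrary jets. So there are leading functions $F_{h+1},\dots,F_{2h}$ which give a second basis of $J$, and whose orders all exceed those of $F_1,\dots,F_h$. Let $k_i$ be the order of $F_i$ and let $J_i\in J\simeq\C^h$ be the jet of $X_{F_i}$.

The vectors $e^{\sqrt{-1}k_i\vartheta}J_i$ form a real basis of $J$ if and only if the determinant with columns $(t^{k_i}J_i,\overline{J_i})$ is non-zero at $t=e^{2\sqrt{-1}\vartheta}$. This determinant is a polynomial in $t$ with top coefficient
\[
\pm\det(J_{h+1},\dots,J_{2h})\ \overline{\det(J_1,\dots,J_h)}\neq0 .
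\]
So we can fix $\vartheta$ for which these vectors form a real basis. The same then holds on a small ball $B_2$ centred at $\xi_0$. Lemma~\ref{reach} applies to the holonomy maps on the levels $\eps=re^{\sqrt{-1}\vartheta}$.

Let $\Phi$ be a first integral as in the theorem. Since $H$ is constant along orbits, these holonomy maps are also those of the covering on which $H$ is single-valued. For all but countably many small $r$, the function $\Phi$ therefore restricts to an invariant meromorphic function on $B_2$. If this restriction were non-constant, one of its level hypersurfaces would meet $B_1$, contrary to Lemma~\ref{reach}. Thus $d\Phi\wedge dH$ vanishes on uncountably many local levels of $H$, and so vanishes identically. \qed

\subsection{Proof of Theorem \ref{B}}
We use two results on vector fields over an algebraically closed field of constants. The first is due to Jaoui and Moosa \cite[Theorem 1.3]{JM}; we quote it in the form given in \cite[Section 1.4]{J2}.

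\begin{fact}\label{JMfact}
Let $X$ be an irreducible variety of positive dimension with a vector field. If its generic type is not minimal, then one of the following holds.
\begin{itemize}
\item[(a)] A generically finite cover of $X$ admits a dominant rational map, compatible with vector fields, to a variety $X'$ with $0<\dim X'<\dim X$.
\item[(b)] $X$ is a generically finite cover of a simple abelian variety of dimension at least two, with a translation-invariant vector field.
\end{itemize}
\end{fact}

The second is a consequence of the trichotomy of Hrushovski and Sokolovi\'c \cite{HS}; see also \cite[Section 5.1]{CFN}.

\begin{fact}\label{HSfact}
A minimal type of transcendence degree at least two over a field of constants is disintegrated.
\end{fact}

Let $\mathcal F\subset k_0(Y)$ be the field of rational first integrals. By Theorem~\ref{A}, it has transcendence degree $0$ or $1$ over $k_0$. Let $k\subset\C$ be the algebraic closure of the field of values of $\mathcal F$ along the general solution $y$, and let $X$ be the locus of $y$ over $k$. Then either $X=Y$, or $X$ is a component of a generic fibre of $\mathcal F$ and is tangent to $\ker dH$. The constants of $k(y)$ are algebraic over $k$, so $y$ is independent from $\C$ over $k$. Thus $d=\dim X\in\{2N-4,2N-5\}$, and it suffices to study the generic type of $X$ over $k$.

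An invariant web on $X$ spreads out to an invariant web on $Y$. By Theorem~\ref{C}, the only irreducible ones of rank strictly between $0$ and $d$ are $\C v$ and, when $X=Y$, also $\ker dH$.

In case (a) of Fact~\ref{JMfact}, the tangent spaces to the fibres form such a web, and its leaves are algebraic. If the web is $\C v$, there are $2N-5\geq3$ independent rational first integrals, contrary to Theorem~\ref{A}. If it is $\ker dH$, there is a non-constant rational first integral, contrary to $X=Y$. In case (b), the translation-invariant line fields give infinitely many invariant webs of rank one, which is impossible.

The type is therefore minimal. Since $d\geq3$, it is disintegrated by Fact~\ref{HSfact}. \qed

\subsection{Irreducibility in the sense of Nishioka and Umemura}

\begin{proof}[Proof of the corollary]
The function $z_{jk}w_{jk}$ is regular and non-constant along another collision divisor, where $dH$ has a pole. So its differential is not proportional to $dH$, and by Theorem~\ref{A} it is not a first integral. It is therefore non-constant along a general solution $y$.

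If it belongs to $K_s$, then $y$ is algebraic over $K_s$, by minimality. Let $i$ be the least index such that $y$ is algebraic over $K_{i+1}$. Again by minimality, $y$ has transcendence degree $d$ over $K_i$. The step $K_i\subset K_{i+1}$ must then be strongly normal, so the type of $y$ over $K_i$ is almost internal to the constants. This contradicts Theorem~\ref{B}, since a disintegrated minimal type is orthogonal to the constants.
\end{proof}

\end{document}
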